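\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\PP}{\mathcal P}
\newcommand{\Sch}{\mathfrak S}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{Linear instability of Poiseuille flow\\ in elongated convex pipes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the laminar flow driven by a constant pressure gradient in a straight pipe of convex cross section. We prove that this flow is linearly unstable at some Reynolds number as soon as the aspect ratio of the section exceeds a universal constant. The result covers rectangular ducts and elliptic pipes, whose instability was known only from formal expansions and numerical computations. In the limit of large aspect ratio, the critical Reynolds number is at most that of plane Poiseuille flow, and we obtain a lower bound as well when the section has tapered ends. For ellipses we derive two-term asymptotics of the unstable eigenvalues.
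\end{abstract}

\section{Introduction}

\subsection{Main assumptions}

We study the eigenvalue problem
\begin{equation}\label{eq:NS}
\begin{cases}
(\lambda+\alpha^2-\Delta)u+R\big(i\alpha Uu+(u'\cdot\nabla U)e_1\big)+(i\alpha p,\nabla p)=0&\text{in }\omega,\\
i\alpha u_1+\operatorname{div}u'=0&\text{in }\omega,\\
u=0&\text{on }\pa\omega.
\end{cases}
\end{equation}
Here $\omega\subset\R^2_{y,z}$, $u=(u_1,u')$, $u'=(u_2,u_3)$, and
\[
-\Delta U=2\ \text{ in }\omega,\qquad U=0\ \text{ on }\pa\omega .
\]
The field $RUe_1$ is the Poiseuille solution of the Navier--Stokes equations in the pipe $\R\times\omega$, with unit viscosity. Problem \eqref{eq:NS} governs its perturbations $e^{\lambda t+i\alpha x}u(y,z)$. We take $\alpha>0$, since $\alpha<0$ is obtained by conjugation and the modes with $\alpha=0$ decay. The critical Reynolds number of the pipe is
\[
R_c(\omega)=\inf\{R>0:\ \eqref{eq:NS}\text{ has an eigenvalue with }\Re\lambda>0\text{ for some }\alpha>0\}.
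\]

Let $S=(-1,1)\times\R$. We call $\omega$ a \emph{section} if it is a bounded convex open subset of $S$ and $\sup d=1$, where $2d(z)$ is the length of the chord $\{y:(y,z)\in\omega\}$. No smoothness is assumed. We write $I=\{d>0\}$ and $L=|I|$. Every bounded convex domain is similar to a section: take the $y$ axis along a direction of minimal width, and recall that the longest chord in any direction is at least as long as that width. Then $L/2$ differs by at most $1$ from the ratio of the diameter to the width.

A sequence of sections $(\omega_n)$ is \emph{tapered} if
\begin{equation}\label{eq:taper}
\sup_{|z-z'|\le1}|d_n(z)-d_n(z')|\to0 .
\end{equation}
Ellipses and rhombi with $L\to\infty$ are tapered, and rectangles are not.

For the flow $R(1-y^2)e_1$ between two plates, let $\Sigma(k,R)$, $k>0$, denote the spectrum of the Orr--Sommerfeld problem
\begin{equation}\label{eq:OS}
(\pa_y^2-k^2)^2\varphi=\big(\lambda+ikR(1-y^2)\big)(\pa_y^2-k^2)\varphi+2ikR\varphi,\qquad\varphi\in H_0^2(-1,1).
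\end{equation}
Let $R_-$ (resp.\ $R_+$) be the infimum of the $R>0$ for which some $\Sigma(k,R)$ meets $\{\Re\lambda\ge0\}$ (resp.\ $\{\Re\lambda>0\}$). Grenier, Guo and Nguyen \cite{GGN} proved that $R_+<\infty$; see also \cite{LWZ}, and \cite{WPN,BLMTW} for computer-assisted proofs. Walters and Bassom \cite[Theorem 1 and Section 4]{WB} recently proved, with computer assistance, the following statement.
\begin{description}
\item[(P)] There is $R_{\rm high}>R_+$ with $R_{\rm high}-R_-<2\cdot10^{-20}$, and both $R_-$ and $R_+$ are of the form $5772.2218162096982371337\ldots$ For $R\le R_{\rm high}$, $\Sigma(k,R)$ has at most one eigenvalue, counted with multiplicity, in $\{\Re\lambda\ge0\}$. For $R=R_-$ there is such an eigenvalue for exactly one $k=\alpha_*$, and this eigenvalue $\lambda_*$ is purely imaginary.
\end{description}

Much less is known for pipes. In the circular pipe, Chen, Wei and Zhang \cite{CWZ} proved linear stability at large $R$, and $R_c=\infty$ is expected. Hocking \cite{Ho} argued in 1977, by a formal expansion, that a sufficiently flat elliptic pipe is unstable. Computations find instability for rectangles of aspect ratio above $3.2$ \cite{TY,TDO}, and for ellipses of aspect ratio above about $10$ \cite{KD}. To our knowledge, $R_c(\omega)<\infty$ had not been proved for any bounded simply connected $\omega$.

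The difficulty is that \eqref{eq:NS} is neither self-adjoint nor separable. An unstable wave between plates provides only a quasimode in the pipe, and a quasimode need not lie near the spectrum. For non-self-adjoint operators, distant boundaries can indeed displace the spectrum by an amount of order one \cite{SS}.

Almog and Helffer \cite{AH} overcame the same difficulty for $-h^2\Delta+iV$ when $V$ is constant on the Dirichlet boundary, as $U$ is here. They localize near the point where the transverse eigenvalue is extremal, and project onto the transverse mode. This produces a complex oscillator in the tangential variable, and an eigenvalue is then detected by showing that the resolvent cannot be holomorphic. We use their scheme, with the Tollmien--Schlichting mode in place of the Airy mode and the widest chord as the extremal point.

For a general convex section there is no single limit oscillator. We then test holomorphy on a trace instead of a quasimode. Normal families of resolvent traces have been used before to produce eigenvalues of operator pencils; see Robert \cite{Ro}.

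\subsection{Main results}

\subsubsection{Arbitrary convex sections}

\begin{theorem}\label{thm:main}
Let $R_1>R_+$. There exist $\alpha>0$, $R\in(0,R_1)$, $\gamma>0$ and $L_0$ with the following property. For every section with $L\ge L_0$, problem \eqref{eq:NS} has at least $\gamma L$ eigenvalues, counted with algebraic multiplicity, in $\{\Re\lambda>\gamma\}$. In particular,
\[
\limsup_{L\to\infty}R_c(\omega)\le R_+\quad\text{uniformly over all sections.}
\]
\end{theorem}

The proof uses no information on \eqref{eq:OS} other than $R_+<\infty$.

\subsubsection{Tapered sections}

\begin{theorem}\label{thm:taper}
If $(\omega_n)$ is tapered, then
\[
R_-\le\liminf R_c(\omega_n)\le\limsup R_c(\omega_n)\le R_+ .
\]
\end{theorem}

By (P), every limit point of $R_c(\omega_n)$ is therefore $5772.2218162096982371337\ldots$

\subsubsection{Elliptic sections}

Given $\alpha,R$, $0<d\le1$ and $\beta\in\R$, let $\Sigma_{d,\beta}$ be the spectrum of \eqref{eq:NS} in the strip $|y|<d$, with $U=d^2-y^2$, on fields of the form $e^{i\beta z}u(y)$. Set $\tau=\alpha/\sqrt{\alpha^2+\beta^2}$. By Squire's transformation (Lemma \ref{lem:squire}), an analytic branch $\lambda^0(k,R)$ of eigenvalues of \eqref{eq:OS} gives the branch
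\begin{equation}\label{eq:branch}
\lambda(d,\beta)=d^{-2}\lambda^0(\alpha d/\tau,Rd^3\tau)=\lambda^0(\alpha,R)-q(1-d)-b\beta^2+O\big((1-d+\beta^2)^2\big)
\end{equation}
of $\Sigma_{d,\beta}$, where, at $k=\alpha$,
\begin{equation}\label{eq:qb}
q=3R\,\pa_R\lambda^0+\alpha\,\pa_k\lambda^0-2\lambda^0,\qquad b=\frac{R\,\pa_R\lambda^0-\alpha\,\pa_k\lambda^0}{2\alpha^2}.
\end{equation}
We call $(\alpha_0,R_0,\lambda_0)$ \emph{admissible} if, for $(\alpha,R)=(\alpha_0,R_0)$,
\begin{itemize}
\item $\lambda_0$ is a simple eigenvalue in $\Sigma(\alpha_0,R_0)$ and $\Re\lambda_0\ge0$;
\item $\lambda_0\notin\Sigma_{d,\beta}$ for $(d,\beta)\ne(1,0)$;
\item $\Re q>0$ and $\Re b>0$.
\end{itemize}
We then set $\mu_j=(2j+1)\sqrt{bq/2}$ for $j\ge0$, with the principal root.

\begin{theorem}\label{thm:ell}
Let $\omega_\e=\{y^2+\e^2z^2<1\}$.
\begin{enumerate}
\item[(i)] If $(\alpha_0,R_0,\lambda_0)$ is admissible, then for every $j\ge0$ problem \eqref{eq:NS} in $\omega_\e$, with $(\alpha,R)=(\alpha_0,R_0)$, has an eigenvalue $\lambda_0-\e\mu_j+o(\e)$ as $\e\to0$. By (P), there are admissible triples with $\Re\lambda_0>0$ and $R_0$ arbitrarily close to $R_+$.
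\item[(ii)] Let $\lambda^0$ be the branch through $\lambda_*$ in (P), and suppose that
\begin{equation}\label{eq:T}
t_*:=\pa_R\Re\lambda^0(\alpha_*,R_-)>0 .
\end{equation}
Then $(\alpha_*,R_-,\lambda_*)$ is admissible, and
\begin{equation}\label{eq:hocking}
R_c(\omega_\e)=R_-+\frac{\Re\mu_0}{t_*}\,\e+o(\e).
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
Formula \eqref{eq:hocking} is the expansion predicted in \cite{Ho}. Classical computations \cite{StSt} give $t_*\approx10^{-2}$. We know of no certified proof of \eqref{eq:T}, so part (ii) is conditional on this one inequality, which is used nowhere else. We obtain no explicit value of $L_0$, and no lower bound for sections that are not tapered.
\end{remark}

Section \ref{s:lower} contains the lower bound. In Section \ref{s:1d} we select the unstable transverse mode. The proofs of Theorems \ref{thm:main} and \ref{thm:taper} are completed in Section \ref{s:upper}, and Theorem \ref{thm:ell} is proved in Section \ref{s:ell}.

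\section{Lower bound}\label{s:lower}

\subsection{Main statement}

All fields are extended by zero to $\R^2$. We write $\|\cdot\|$ for the $L^2$ norm, $|u|_1^2=|u|^2+|\nabla u|^2$, and $\|u\|_1=\||u|_1\|$. For a section or a strip $\omega$, let
\[
V(\omega)=\{u\in H_0^1(\omega,\C^3):\ i\alpha u_1+\operatorname{div}u'=0\},
\]
and let $\|\cdot\|_*$ be the norm of its antidual. Set $a_\lambda(u,v)=\int\mathfrak a[u,v]$, where
\[
\mathfrak a[u,v]=\nabla u:\nabla\bar v+(\lambda+\alpha^2+i\alpha RU)\,u\cdot\bar v+R(u'\cdot\nabla U)\bar v_1 .
\]
The weak form of \eqref{eq:NS} is $a_\lambda(u,\cdot)=0$ on $V(\omega)$. The associated operator is a bounded perturbation of a Stokes operator. In a section its resolvent is compact.

\begin{proposition}\label{prop:lower}
Let $(\omega_n)$ be tapered, and let $(\alpha_n,R_n,\lambda_n)\to(\alpha,R,\lambda)$ with $\alpha_n,R_n>0$ and $\Re\lambda\ge0$. Suppose that $u_n\in V(\omega_n)$ satisfy $\|u_n\|_1=1$ and $\|a_{\lambda_n}(u_n,\cdot)\|_*\to0$. Then $\alpha>0$, $R\ge R_-$, and $\lambda\in\Sigma_{d,\beta}$ for some $\beta\in\R$ and some $d$ with
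\[
0<d\le\limsup_{n\to\infty}\ \sup_{\supp u_n}d_n .
\]
\end{proposition}

\subsection{Preliminary lemmas}

\begin{lemma}\label{lem:U}
\emph{(a)} There is $C_0\ge2$ such that $0\le U\le1$ and $|\nabla U|\le C_0$ in every section.

\emph{(b)} Let $z_n\in I_n$ satisfy $\dist(z_n,\pa I_n)\to\infty$ and $d_n(z_n)\to d>0$. Along a subsequence, the walls of $\omega_n-(0,z_n)$ converge locally uniformly to those of a strip $\{|y-c|<d\}$. The translates of $U_n$ and $\nabla U_n$ converge a.e.\ to $(d^2-(y-c)^2)_+$ and its gradient.
\end{lemma}

\begin{proof}
The maximum principle gives $0\le U\le1-y^2$. At a boundary point, take a half disc of radius $2$ bounded by a supporting line. Compare $U$ with the solution of $-\Delta w=2$ that equals $0$ on the diameter and $1$ on the arc. This gives $U\le C\dist(\cdot,\pa\omega)$, and the interior gradient estimate proves (a).

The walls are graphs of a concave and a convex function with values in $[-1,1]$. Their slopes at $z$ are therefore at most $2/\dist(z,\pa I_n)$. A locally uniform limit of the translates of $U_n$ is a bounded solution of $-\Delta U=2$ in the limit strip that vanishes on its walls. Such a solution is unique, and the gradients converge by interior regularity.
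\end{proof}

By (a) and the identity $a_\lambda(u,u)=0$, every eigenvalue of \eqref{eq:NS} satisfies
\begin{equation}\label{eq:box}
\Re\lambda+\alpha^2\le C_0R,\qquad|\Im\lambda|\le(\alpha+C_0)R .
\end{equation}

\begin{lemma}\label{lem:squire}
\emph{(a)} In $\{\Re\lambda\ge0\}$, the sets $\Sigma_{d,\beta}$ and $d^{-2}\Sigma(\alpha d/\tau,Rd^3\tau)$ coincide, with algebraic multiplicities.

\emph{(b)} For each $R_1$, the set of $(k,R,\lambda)$ with $R\le R_1$, $\lambda\in\Sigma(k,R)$ and $\Re\lambda\ge0$ is compact in $(0,\infty)^2\times\C$.
\end{lemma}

\begin{proof}
Part (a) is Squire's observation \cite{Sq}. In the unknowns $u_2$ and $\beta u_1-\alpha u_3$ the problem is triangular. With $k^2=\alpha^2+\beta^2$, the first diagonal block is
\begin{equation}\label{eq:OSd}
(\pa_y^2-k^2)^2u_2=(\lambda+i\alpha RU)(\pa_y^2-k^2)u_2+2i\alpha Ru_2,\qquad u_2\in H^2_0(-d,d).
\end{equation}
The dilation $y=dY$ turns it into \eqref{eq:OS} with the stated parameters. The second block is the Dirichlet realization of $\lambda+k^2-\pa_y^2+i\alpha RU$, which is invertible for $\Re\lambda\ge0$.

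For (b), multiply \eqref{eq:OS} by $\bar\varphi$ and integrate. The real part gives
\[
\Re\lambda\,(\|\varphi'\|^2+k^2\|\varphi\|^2)+\|\varphi''\|^2+2k^2\|\varphi'\|^2+k^4\|\varphi\|^2\le2kR\|\varphi\|\|\varphi'\| .
\]
Hence $kR\ge c$, $k^2\le CR$, and $\Re\lambda$ is bounded. The imaginary part bounds $\Im\lambda$.
\end{proof}

We shall also need cutoffs that preserve incompressibility. For a real function $\chi(z)$, set
\[
T_\chi u=\chi u+i\alpha^{-1}\chi'u_3\,e_1 .
\]
Then $T_\chi$ preserves the constraint in $V(\omega)$, and pointwise
\begin{equation}\label{eq:comm}
\big|\mathfrak a[T_\chi u,v]-\chi\,\mathfrak a[u,v]\big|+\big|\mathfrak a[u,T_\chi v]-\chi\,\mathfrak a[u,v]\big|\le C(|\chi'|+|\chi''|)\,|u|_1|v|_1 .
\end{equation}
The constant is uniform when $\alpha,\alpha^{-1},R,\lambda$ are bounded.

Smooth compactly supported solenoidal fields are dense in $V$ of a strip. To see this, centre the strip at $y=0$, cut off with $T_\chi$, replace $u$ by $(u_1/r,u_2,u_3/r)(y/r,z)$ with $r\uparrow1$, and mollify.

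\subsection{Proof of Proposition \ref{prop:lower}}

\paragraph{Choice of a centre.}
Write $a_{\lambda_n}(u_n,v)=\langle r_n,v\rangle_{H^1}$ with $r_n\in V(\omega_n)$, and put $\delta_n=\|r_n\|_1+1/n$, so that $\delta_n\to0$. Take $v=u_n$ and use the Poincar\'e inequality in $S$. This gives $\|u_n'\cdot\nabla U_n\|\ge c>0$ for large $n$. Let
\[
A_n(s)=\int_{|z-s|<1}|u_n'\cdot\nabla U_n|^2,\qquad B_n(s)=\int\frac{|u_n|_1^2+\delta_n^{-2}|r_n|_1^2}{1+(z-s)^2}.
\]
Since $\int A_n\,ds\ge2c^2$ and $\int B_n\,ds\le2\pi$, there is $z_n$ with $A_n(z_n)\ge(c^2/\pi)B_n(z_n)>0$.

Translate $z_n$ to $0$, and divide $u_n$ and $r_n$ by $B_n(z_n)^{1/2}$. Along a subsequence, $r_n\to0$ in $H^1_{\rm loc}$, and $u_n\to u$ weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. Moreover $\int(1+z^2)^{-1}|u|_1^2\le1$, and
\begin{equation}\label{eq:mass}
\int_{|z|<1}|u_n'\cdot\nabla U_n|^2\ge c^2/\pi .
\end{equation}

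\paragraph{The limit problem.}
We may assume that $d_n(z_n)\to d$. By \eqref{eq:taper} and \eqref{eq:mass}, $d$ satisfies the stated upper bound. If $d=0$, then \eqref{eq:taper} and the Poincar\'e inequality in $y$ contradict \eqref{eq:mass}. So $d>0$, and \eqref{eq:taper} gives $\dist(z_n,\pa I_n)\to\infty$. Lemma \ref{lem:U}(b) applies, and we centre the limit strip at $y=0$. Since the limit profile does not depend on $z$, \eqref{eq:mass} gives $u_2\neq0$.

For $\varphi\in C_c^\infty$ of the limit strip, use the solenoidal test fields
\[
\big(i\alpha_n\pa_y\varphi,\ (\alpha_n^2-\pa_z^2)\varphi,\ \pa_y\pa_z\varphi\big).
\]
They converge even if $\alpha=0$. In the limit, $u_2$ solves \eqref{eq:OSd} with $k^2$ replaced by $\alpha^2-\pa_z^2$.

Since $\pa_yu_2=-i\alpha u_1-\pa_zu_3$, the Fourier transform of $u_2$ in $z$ is a tempered distribution in $\beta$ with values in $H_0^2(-d,d)$. It is annihilated by the operator $H_0^2\to H^{-2}$ defined by \eqref{eq:OSd}, which is Fredholm of index zero and polynomial in $\beta$. If this operator were invertible for all real $\beta$, its inverse would be smooth in $\beta$, and $u_2$ would vanish. Hence \eqref{eq:OSd} has a nonzero solution for some $\beta$.

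When $\alpha R=0$ the operator is coercive, so $\alpha,R>0$. By Lemma \ref{lem:squire}(a), $\lambda\in\Sigma_{d,\beta}$ and $R\ge Rd^3\tau\ge R_-$. \qed

\medskip
Applied to eigenfunctions, Proposition \ref{prop:lower} and \eqref{eq:box} give the lower bound in Theorem~\ref{thm:taper}.

\section{1D operators}\label{s:1d}

We need an unstable eigenvalue that depends analytically on the parameters and is strictly dominant at $(d,\beta)=(1,0)$. We obtain one by maximizing a weighted growth rate with generic exponents.

\begin{proposition}\label{prop:1d}
Let $R_1>R_+$. There exist $\alpha>0$, $R<R_1$ and $\lambda_0\in\Sigma(\alpha,R)$, with $\gamma_0:=\Re\lambda_0>0$, such that:
\begin{enumerate}
\item[(a)] $\Re\zeta\le\gamma_0\,d\,\tau$ for all $0<d\le1$, $\beta\in\R$ and $\zeta\in\Sigma_{d,\beta}$.
\item[(b)] For $(k,R')$ near $(\alpha,R)$, a fixed disc around $\lambda_0$ contains exactly one point $\lambda^0(k,R')$ of $\Sigma(k,R')$. It is analytic in $(k,R')$ and has constant algebraic multiplicity $m$.
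\item[(c)] The coefficients \eqref{eq:qb} satisfy $\Re q>0$ and $\Re b>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Gamma(k,R')$ be the positive part of $\max\Re\Sigma(k,R')$. By Lemma \ref{lem:squire}(b) and analytic perturbation theory, $\Gamma$ is continuous, and its restriction to $R'\le R_1$ has compact support.

Consider the countably many pairs $(O,D)$, where $O\Subset(0,\infty)^2$ is a rational open rectangle and $D$ is a rational disc, such that $\Sigma(k,R')$ meets $D$ but not $\pa D$ for all $(k,R')\in O$. The mean $\ell$ of the eigenvalues $\lambda_1,\dots,\lambda_m$ in $D$ is analytic on $O$. So are the sums $\sum_i(\lambda_i-\ell)^l$ for $l\ge2$. The set $E\subset O$ where all the $\lambda_i$ coincide is their common zero set. Thus either $E=O$, or $E$ has measure zero. In the second case, the image of $E\cap\{\Re\ell>0,\ R'<R_1\}$ under the smooth map
\begin{equation}\label{eq:map}
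(k,R')\mapsto(k\pa_k,\,R'\pa_{R'})\log\big((R_1-R')\Re\ell\big)
\end{equation}
has measure zero. Choose $(p_1,p_2)\in(0,1)\times(2,3)$ outside all these null sets.

Let $(\alpha,R)$ maximize $\Gamma(k,R')\,k^{-p_1}R'^{\,-p_2}(R_1-R')$ over $R'\le R_1$. The maximum is positive, so $R<R_1$. Pick $\lambda_0\in\Sigma(\alpha,R)$ with $\Re\lambda_0=\Gamma(\alpha,R)$. Pick also a pair $(O,D)$ with $(\alpha,R)\in O$ and $D\cap\Sigma(\alpha,R)=\{\lambda_0\}$.

We have $\Re\ell\le\Gamma$ on $O$, with equality at $(\alpha,R)$. Hence $(\alpha,R)$ is also a local maximum of $(\Re\ell)\,k^{-p_1}R'^{\,-p_2}(R_1-R')$. The map \eqref{eq:map} therefore sends the point $(\alpha,R)\in E$ to $(p_1,p_2)$. By the choice of $(p_1,p_2)$ we must have $E=O$, which is (b).

For $R'\le R$, maximality gives $\Gamma(k,R')\le\gamma_0(k/\alpha)^{p_1}(R'/R)^{p_2}$. By Lemma \ref{lem:squire}(a), every $\zeta\in\Sigma_{d,\beta}$ satisfies
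\[
\Re\zeta\le d^{-2}\Gamma(\alpha d/\tau,Rd^3\tau)\le\gamma_0\,d^{\,p_1+3p_2-2}\,\tau^{\,p_2-p_1}\le\gamma_0\,d\,\tau .
\]
This is (a). Comparing it with \eqref{eq:branch} gives (c).
\end{proof}

\section{Upper bound}\label{s:upper}

\subsection{Goals and notation}

Fix $\alpha,R,\lambda_0$ as in Proposition \ref{prop:1d}, and put $\Lambda=1+C_0R$. For $\lambda\in[\Lambda,\Lambda+1]$ we have $\Re a_\lambda(u,u)\ge\|u\|_1^2$, in a section or in a strip contained in $S$. For $f\in H^{-1}(\R^2,\C^3)$, define $Gf\in V(\omega)$ by
\[
a_\lambda(Gf,v)=\langle f,v\rangle\qquad\text{for all }v\in V(\omega).
\]
For a section, the nonzero eigenvalues of $G=G(\lambda)$ on $L^2$ are the $(\lambda-\lambda_j)^{-1}$, where the $\lambda_j$ are the eigenvalues of \eqref{eq:NS}. The multiplicities agree.

We compute the limit of $L^{-1}\tr G(\lambda)^2$ and show that its analytic continuation is singular at $\lambda_0$. We write $\Sch_p$ for the Schatten classes. We use the inequalities of H\"older and Weyl, Lidskii's theorem, and the bound
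\begin{equation}\label{eq:KSS}
\|f(x)g(-i\nabla)\|_{\Sch_p}\le C\|f\|_{L^p}\|g\|_{L^p},\qquad 2\le p<\infty ;
\end{equation}
see \cite[Chapters 1--4]{Si}.

\subsection{Localized resolvent estimates}

Let $K_s$ be multiplication by the indicator function of $(-1,1)\times(s,s+1)$.

\begin{lemma}\label{lem:HS}
Uniformly over all sections, all $s\in\R$ and all $\lambda\in[\Lambda,\Lambda+1]$,
\[
\|GK_s\|_{\Sch_2}+\|G^*K_s\|_{\Sch_2}\le C .
\]
In the situation of Lemma \ref{lem:U}(b), the translated operators satisfy $G_nK_0\to G_\infty K_0$ and $G_n^*K_0\to G_\infty^*K_0$ in $\Sch_2$, where $G_\infty$ belongs to the limit strip.
\end{lemma}

\begin{proof}
By translation we may take $s=0$. Let $w=(1+\delta^2z^2)^{1/2}$, so that $|(w^2)'|+|(w^2)''|\le C\delta w^2$. For a small fixed $\delta$, \eqref{eq:comm} gives
\[
\Re a_\lambda(u,T_{w^2}u)\ge\tfrac12\|w|u|_1\|^2 .
\]
With $u=Gf$, the left side is at most $C\|wf\|_{H^{-1}}\|w|u|_1\|$. Hence $\|wGf\|_1\le C\|wf\|_{H^{-1}}$.

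Let $J=(1-\Delta)^{1/2}$ on $\R^2$. We have shown that $X=JwGw^{-1}J$ is uniformly bounded on $L^2$. Now
\begin{equation}\label{eq:factor}
GK_0=(\mathbf 1_Sw^{-1}J^{-1})\,X\,(J^{-1}wK_0).
\end{equation}
The outer factors do not depend on $\omega$, and they lie in $\Sch_3$ by \eqref{eq:KSS}. So $GK_0$ is uniformly bounded in $\Sch_{3/2}\subset\Sch_2$.

In the situation of Lemma \ref{lem:U}(b), any weak $H^1$ limit of $G_nf$ lies in $V$ of the limit strip. It satisfies the limit equation against compactly supported solenoidal fields. These are dense, so $G_nf\rightharpoonup G_\infty f$, and $X_n\to X_\infty$ weakly. Approximating the outer factors of \eqref{eq:factor} in $\Sch_3$ by operators of finite rank, we get convergence in $\Sch_{3/2}$. The same proof applies to the adjoint form.
\end{proof}

Let $(\omega_n)$ be sections with $I_n=(0,L_n)$ and $L_n\to\infty$. The functions $d_n(L_n\,\cdot)$ are concave. Along a subsequence they converge pointwise on $(0,1)$ to a concave function $d$. Each of them lies above a tent function of height $1$ on $(0,1)$, so $d>0$ and $\sup d=1$.

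Define positive measures on $\C$, counting algebraic multiplicities, by
\[
M_n=\frac1{L_n}\sum_j\delta_{\lambda_j(\omega_n)},\qquad M=\frac1{2\pi}\int_0^1\!\!\int_\R\ \sum_{\zeta\in\Sigma_{d(Z),\beta}}\delta_\zeta\ d\beta\,dZ .
\]

\begin{lemma}\label{lem:trace}
We have
\begin{equation}\label{eq:weyl}
\sup_n\int|\Lambda-\zeta|^{-2}dM_n(\zeta)+\int|\Lambda-\zeta|^{-2}dM(\zeta)<\infty .
\end{equation}
Moreover, for $\lambda\in[\Lambda,\Lambda+1]$,
\begin{equation}\label{eq:limit}
\int(\lambda-\zeta)^{-2}dM_n(\zeta)\longrightarrow g(\lambda):=\int(\lambda-\zeta)^{-2}dM(\zeta).
\end{equation}
\end{lemma}

\begin{proof}
We have $\int K_s\,ds=\mathbf 1_S$, and $G_nK_s=0$ unless $-1<s<L_n$. Therefore
\[
\|G_n\|_{\Sch_2}^2=\int_{-1}^{L_n}\|G_nK_s\|^2_{\Sch_2}ds\le CL_n,\qquad\tr G_n^2=\int_{-1}^{L_n}\langle G_nK_s,G_n^*K_s\rangle_{\Sch_2}\,ds .
\]
Weyl's inequality gives the bound on $M_n$. By Lidskii's theorem, the left side of \eqref{eq:limit} equals $L_n^{-1}\tr G_n^2$.

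In a strip of half width $d$, $G_\infty$ is a Fourier multiplier in $z$. Its symbol $G_{d,\beta}$ has the nonzero eigenvalues $(\lambda-\zeta)^{-1}$, $\zeta\in\Sigma_{d,\beta}$. By Plancherel's theorem,
\[
\|G_\infty K_0\|_{\Sch_2}^2=\frac1{2\pi}\int\|G_{d,\beta}\|^2_{\Sch_2}d\beta,\qquad\langle G_\infty K_0,G_\infty^*K_0\rangle_{\Sch_2}=\frac1{2\pi}\int\tr G_{d,\beta}^2\,d\beta .
\]
These quantities do not depend on the position of the strip. For each $Z\in(0,1)$, apply Lemma \ref{lem:HS} with $z_n=L_nZ$. The first identity and Weyl's inequality give the bound on $M$. The second identity, Lidskii's theorem and dominated convergence in $Z$ give \eqref{eq:limit}.
\end{proof}

\subsection{Contribution of the widest chords}

By Proposition \ref{prop:1d}(a) and \eqref{eq:weyl}, $g$ is holomorphic in $\{\Re\lambda>\gamma_0\}$. The position of $\supp M$ alone does not force a singularity, because the transform of a positive measure may continue analytically into its support. Convexity of the section rules out this cancellation.

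\begin{lemma}\label{lem:sing}
For small $t>0$ we have $|g(\lambda_0+t)|\ge c\,t^{-1/2}$.
\end{lemma}

\begin{proof}
Let $F(s)=|\{Z\in(0,1):1-d(Z)\le s\}|$. Since $d$ is concave with supremum $1$, $F$ is concave and nondecreasing on $[0,\infty)$, and $F=1$ on $[1,\infty)$. Hence $F(t)\ge t$ for $t\le1$, and $F'(s)\le F(t)/t$ for $s\ge t$. We write $dF$ for the associated measure, which has an atom $F(0)$ at $0$.

\emph{Projection onto the transverse mode.} Put $s=1-d$ and $Q=\{0\le s\le\delta,\ |\beta|\le\delta\}$, with $\delta$ small. By Proposition \ref{prop:1d}(a),(b), all the eigenvalues of the $\Sigma_{d,\beta}$ stay at a fixed distance from $\lambda_0$, except for the branch \eqref{eq:branch} over $Q$. With \eqref{eq:weyl}, this gives
\[
g(\lambda_0+t)=\frac m{2\pi}\iint_Q\big(t+\lambda_0-\lambda(1-s,\beta)\big)^{-2}d\beta\,dF(s)+O(1).
\]
On $Q$, both $\lambda_0-\lambda(1-s,\beta)$ and $qs+b\beta^2$ have real part at least $c(s+\beta^2)$. They differ by $O((s+\beta^2)^2)$. Replacing the first by the second therefore costs at most
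\[
C\iint\frac{d\beta\,dF(s)}{t+s+\beta^2}\le C\int\frac{dF(s)}{(t+s)^{1/2}}\le C\Big(\frac{F(t)}{t^{1/2}}+\frac{F(t)}t\int_t^1\frac{ds}{s^{1/2}}\Big)\le C\frac{F(t)}t .
\]
Extending the integration to $s\le1$ and $\beta\in\R$ costs $O(1)$. For $\Re A>0$ we have $\int_\R(A+b\beta^2)^{-2}d\beta=\frac\pi2b^{-1/2}A^{-3/2}$. We obtain
\begin{equation}\label{eq:gW}
g(\lambda_0+t)=\frac m{4\sqrt b}\,W(t)+O\Big(\frac{F(t)}t\Big),\qquad W(t)=\int(t+qs)^{-3/2}dF(s).
\end{equation}

\emph{Absence of cancellation.} Let $\nu=-F''$, a positive measure on $(0,\infty)$. Then $F(t)=F(0)+\int\min(s,t)\,d\nu(s)$, and
\[
qW(t)=qF(0)\,t^{-3/2}+2\int\big(t^{-1/2}-(t+qs)^{-1/2}\big)d\nu(s).
\]
Since $\Re q>0$,
\[
\Re\big(t^{-1/2}-(t+qs)^{-1/2}\big)\ge t^{-1/2}-(t+s\Re q)^{-1/2}\ge c\,t^{-3/2}\min(s,t).
\]
Thus $\Re(qW(t))\ge c\,t^{-3/2}F(t)$. This dominates the error in \eqref{eq:gW} as $t\to0$. The lemma follows from $F(t)\ge t$.
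\end{proof}

\subsection{Eigenvalue existence}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If the theorem fails for our choice of $\alpha$ and $R$, there are sections with $L_n\to\infty$ and
\begin{equation}\label{eq:few}
M_n(\{\Re\zeta>\gamma_0/2\})\to0 .
\end{equation}
Pass to a subsequence as above, and set
\[
g_n(\lambda)=\int_{\Re\zeta\le\gamma_0/2}(\lambda-\zeta)^{-2}dM_n(\zeta).
\]
By \eqref{eq:weyl}, these functions are holomorphic and locally uniformly bounded in $\{\Re\lambda>\gamma_0/2\}$. By \eqref{eq:box}, all eigenvalues satisfy $\Re\zeta\le\Lambda-1$. So \eqref{eq:limit} and \eqref{eq:few} give $g_n\to g$ on $[\Lambda,\Lambda+1]$.

By Vitali's theorem, $g_n$ converges to a function holomorphic in $\{\Re\lambda>\gamma_0/2\}$. This limit coincides with $g$ in $\{\Re\lambda>\gamma_0\}$. Hence $g(\lambda_0+t)$ stays bounded as $t\downarrow0$, which contradicts Lemma \ref{lem:sing}.
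\end{proof}

A tapered sequence has $L_n\to\infty$, so the proof of Theorem \ref{thm:taper} is complete as well.

\section{Elliptic sections}\label{s:ell}

Fix an admissible triple $(\alpha_0,R_0,\lambda_0)$, with its coefficients $b$ and $q$. The effective operator is
\[
H=-b\,\pa_\sigma^2+\tfrac12q\,\sigma^2,\quad\text{with form domain }B^1=\{\psi\in H^1(\R):\sigma\psi\in L^2\}.
\]
Its spectrum is $\{\mu_j\}_{j\ge0}$, and its eigenfunctions $\psi_j$ are Schwartz functions \cite[Section 14.5]{Da}.

Throughout this section we work along sequences on which $\e\to0$ and $(\alpha,R,\lambda)\to(\alpha_0,R_0,\lambda_0)$, and we omit the index. We write
\[
Z=\e z,\qquad\lambda=\lambda^0(\alpha,R)-\e\mu,\qquad\varphi_\e(z)=\e^{1/4}\varphi(\e^{1/2}z).
\]

\subsection{Local coordinates and approximate operator}

In $\omega_\e$ we have $d=\sqrt{1-Z^2}$ and $U=(d^2-y^2)/(1+\e^2)$. For $|Z|\le1/2$ we straighten the walls by the Piola transformation
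\[
(\PP v)(dY,z)=d^{-1}\big(v_1,\ d\,v_2+Yd'v_3,\ v_3\big)(Y,z),\qquad |Y|<1 .
\]
It preserves the constraint and commutes with every $T_\chi$.

Let $\mathfrak a_d$ be the density on $S$ obtained by transporting $\mathfrak a$ by $\PP$ when $d$ is constant and $U=d^2-y^2$. Put $\mathfrak w=-\frac12\pa_d\mathfrak a_d|_{d=1}$, and let $a^S=\int\mathfrak a_1$ be the form of the strip $S$. We have $d=1-Z^2/2+O(Z^4)$, $|d'|+|\pa_zU|=O(\e|Z|)$ and $d''=O(\e^2)$. Hence, for $v$ supported in $|Z|\le1/2$,
\begin{equation}\label{eq:expand}
\begin{gathered}
a_\lambda(\PP v,\PP h)=a^S(v,h)+p(v,h),\\
p(v,h)=\int Z^2\,\mathfrak w[v,h]+O\Big(\int(Z^4+\e|Z|+\e^2)|v|_1|h|_1\Big).
\end{gathered}
\end{equation}

The Fourier transform in $z$ decomposes $a^S$ into forms $a^\beta$ on fibre spaces $V_\beta$. For small $\beta$, let $\phi_\beta,\phi_\beta^*\in V_\beta$ be the eigenvector and the adjoint eigenvector of the simple eigenvalue $\lambda(1,\beta)$. We choose them smooth in $(\beta,\alpha,R)$, with $\langle\phi_\beta,\phi_\beta^*\rangle=1$. Let $\phi,\phi^*$ be their values at $(0,\alpha_0,R_0)$. Differentiate in $d$ the eigenvalue equation for $\lambda(d,0)$, and test it with $\phi^*$. At $(\alpha_0,R_0,\lambda_0)$ this gives
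\begin{equation}\label{eq:FH}
\int_{-1}^1\mathfrak w[\phi,\phi^*]\,dY=q/2 .
\end{equation}

\subsection{Projection onto the transverse mode}

Fix a real $\theta\in C_c^\infty(\R)$, equal to $1$ near $0$. We take its support so small that, on it,
\begin{equation}\label{eq:coer}
\Re\big(\lambda(1,0)-\lambda(1,\beta)\big)\ge c\beta^2 .
\end{equation}
Define $\Psi:L^2(\R)\to V(S)$ by $\widehat{\Psi\xi}=\theta\,\hat\xi\,\phi_\beta^*$. Its $L^2$ adjoint is given by $\widehat{\Psi^*v}=\theta\,\langle\hat v,\phi_\beta^*\rangle$. With $D=-i\pa_z$,
\begin{equation}\label{eq:proj}
a^S(v,\Psi\xi)=\big\langle(\lambda-\lambda(1,D))\Psi^*v,\ \xi\big\rangle .
\end{equation}
The symbols are smooth and compactly supported, so the commutators $[Z,\Psi]$ and $[Z,\Psi^*]$ are $O(\e)$ from $L^2$ to $H^1$.

\begin{lemma}\label{lem:one}
Suppose that $h\in V(S)$ is bounded and $\|a^S(h,\cdot)\|_*\to0$. Then $\xi=\Psi^*h$ satisfies
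\[
\|\xi'\|+\|h-\xi\phi\|_1+\|\Psi\xi-\xi\phi^*\|_1\to0 .
\]
\end{lemma}

\begin{proof}
The squared norms of $V(S)$ and of its antidual are the integrals in $\beta$ of the squared fibre norms. Fix a small $\delta>0$. For $|\beta|\ge\delta$ the forms $a^\beta$ are uniformly invertible. This follows from coercivity for large $\beta$, and from admissibility on compact sets. Hence the part of $h$ with frequencies $|\beta|\ge\delta$ tends to $0$ in $H^1$.

For $|\beta|\le\delta$, the forms are uniformly invertible on $\{\langle\cdot,\phi^*_\beta\rangle=0\}$, because $\lambda_0$ is simple. This subspace contains $\hat h-\hat\xi\phi_\beta$, and
\[
a^\beta(\hat h-\hat\xi\phi_\beta,\,v)=a^\beta\big(\hat h,\,v-\langle v,\phi_\beta\rangle\phi_\beta^*\big),\qquad v\in V_\beta .
\]
So $\hat h-\hat\xi\phi_\beta\to0$ in $L^2(|\beta|\le\delta;H^1)$. Finally, $\phi_\beta-\phi$ and $\phi_\beta^*-\phi^*$ are $O(\delta)+o(1)$ in $H^1$ for $|\beta|\le\delta$. The upper limit of the quantity in the lemma is thus $O(\delta)$, and $\delta$ is arbitrary.
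\end{proof}

\begin{proposition}\label{prop:red}
Let $u\in V(\omega_\e)$ and $f=a_\lambda(u,\cdot)$ satisfy $\|u\|_1\le C$ and $\|f\|_*\le C\e$. Suppose that $\Re\mu\le C$, and that either $\mu$ is bounded or $\|u\|_1=1$. Then, along a subsequence, $\mu\to\mu_\infty\in\C$, and there is $\psi_\infty\in B^1$, nonzero if $\|u\|_1=1$, such that:
\begin{enumerate}
\item[(a)] if $\|f\|_*=o(\e)$, then $(H-\mu_\infty)\psi_\infty=0$;
\item[(b)] if $f=\e\langle\Phi_\e\phi,\cdot\rangle$ for a fixed $\Phi\in L^2(\R)$, then $(H-\mu_\infty)\psi_\infty=\Phi$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: Localization near the widest chord.} Let $\chi\in C_c^\infty(-1,1)$ equal $1$ on $[-\frac12,\frac12]$, and put $\chi_\eta=\chi(Z/\eta)$. Fix $\eta>0$. For small $\e$, all fields $h\in V(\omega_\e)$ supported in $|Z|\ge\eta/4$ satisfy
\[
\|h\|_1\le C_\eta\|a_\lambda(h,\cdot)\|_* .
\]
Otherwise Proposition \ref{prop:lower} would give $\lambda_0\in\Sigma_{d,\beta}$ with $d<1$, which admissibility excludes. Take $h=T_{1-\chi_{\eta/2}}u$ and use \eqref{eq:comm}. This gives $\|u\|_{H^1(|Z|>\eta/2)}\le C_\eta\e$. By a diagonal argument we may let $\eta\to0$ so slowly that
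\[
\eta\ge\e^{1/4},\qquad\|u\|_{H^1(|Z|>\eta/2)}\le\e^{3/4}.
\]

Let $v=\PP^{-1}T_{\chi_\eta}u\in V(S)$. It is bounded and supported in $|Z|\le\eta$, and $\|v\|_1\ge c\|u\|_1-o(1)$. By \eqref{eq:comm} and \eqref{eq:expand},
\begin{equation}\label{eq:v}
a^S(v,h)+p(v,h)=f(\PP T_{\chi_\eta}h)+O(\e^{3/2})\|h\|_1,\qquad h\in V(S).
\end{equation}

\emph{Step 2: Reduction to one mode.} Set
\[
\psi=\Psi^*v,\qquad N=\|Z|v|_1\|+\e^{1/2}.
\]
By \eqref{eq:v}, $\|a^S(v,\cdot)\|_*\le C(\eta N+\e)\to0$. Lemma \ref{lem:one} gives
\begin{equation}\label{eq:nontriv}
\|v\|_1\le C\|\psi\|+o(1).
\end{equation}

Next let $\tilde Z=Z\chi_{2\eta}$, which equals $Z$ on $\supp v$. We have $|\tilde Z|\le2\eta$ and $|\tilde Z'|+|\tilde Z''|\le C\e$. By \eqref{eq:comm},
\[
\|T_{\tilde Z}v\|_1\le CN,\qquad\|a^S(T_{\tilde Z}v,\cdot)\|_*\le C\eta(\eta N+\e)+C\e=o(N).
\]
Apply Lemma \ref{lem:one} to $h=T_{\tilde Z}v/N$, and commute $Z$ with $\Psi$ and $\Psi^*$. We obtain
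\begin{equation}\label{eq:Z}
\|(Z\psi)'\|+\|Zv-Z\psi\,\phi\|_1+\|Z\Psi\psi-Z\psi\,\phi^*\|_1=o(N).
\end{equation}
In particular $\|Z\psi\|\le CN$ and $N\le C(\|Z\psi\|+\e^{1/2})$.

In \eqref{eq:expand}, take $h=\Psi\psi$ and move one factor $Z$ onto each argument of $\mathfrak w$. This costs $O(\e N)$. The remainder in \eqref{eq:expand} is $O(\eta^2N^2+\e N)$. Both errors are $o(N^2)$. Hence \eqref{eq:FH} and \eqref{eq:Z} give
\[
p(v,\Psi\psi)=\tfrac12q\|Z\psi\|^2+o(N^2).
\]

\emph{Step 3: Compactness at the scale $\e^{-1/2}$.} Take $h=\Psi\psi$ in \eqref{eq:v}, and use \eqref{eq:proj}:
\[
-\e\mu\|\psi\|^2+\big\langle(\lambda(1,0)-\lambda(1,D))\psi,\psi\big\rangle+\tfrac12q\|Z\psi\|^2=O(\e)+o(\|Z\psi\|^2).
\]
Take real parts, and use \eqref{eq:coer}, $\Re q>0$ and $\Re\mu\le C$. This gives
\[
\|\psi'\|^2+\|Z\psi\|^2\le C\e .
\]
Hence $N\le C\e^{1/2}$, and the same identity gives $|\mu|\,\|\psi\|^2\le C$. By \eqref{eq:nontriv}, $\mu$ is bounded in both cases of the proposition.

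The functions $\e^{-1/4}\psi(\e^{-1/2}\sigma)$ are bounded in $B^1$. A subsequence converges weakly in $B^1$, and strongly in $L^2$, to some $\psi_\infty$. If $\|u\|_1=1$, then $\psi_\infty\ne0$ by \eqref{eq:nontriv}.

\emph{Step 4: The limit equation.} Let $\varphi\in C_c^\infty(\R)$. Then
\[
\|\Psi\varphi_\e-\varphi_\e\phi^*\|_1=o(1),\qquad\|Z\Psi\varphi_\e-Z\varphi_\e\phi^*\|_1=o(\e^{1/2}).
\]
As in Step 2, $p(v,\Psi\varphi_\e)=\frac12q\langle Z\psi,Z\varphi_\e\rangle+o(\e)$. Take $h=\Psi\varphi_\e$ in \eqref{eq:v} and divide by $\e$. By \eqref{eq:proj} and \eqref{eq:branch},
\[
\langle(H-\mu_\infty)\psi_\infty,\varphi\rangle=\lim\e^{-1}f(\PP T_{\chi_\eta}\Psi\varphi_\e).
\]
Since $\e^{1/2}\ll\eta\to0$, we have $\PP T_{\chi_\eta}\Psi\varphi_\e-\varphi_\e\phi^*\to0$ in $L^2$. The right side is therefore $0$ in case (a), and $\langle\Phi,\varphi\rangle$ in case (b).
\end{proof}

\subsection{Eigenvalue existence}

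\begin{proposition}\label{prop:exist}
Let $j\ge0$, and let $(\alpha,R)\to(\alpha_0,R_0)$ as $\e\to0$. Then \eqref{eq:NS} in $\omega_\e$ has an eigenvalue $\lambda^0(\alpha,R)-\e\mu_j+o(\e)$.
\end{proposition}

\begin{proof}
Let $\delta>0$ be so small that the disc $|\mu-\mu_j|\le\delta$ contains no other point of the spectrum of $H$. For small $\e$, uniformly on its boundary,
\begin{equation}\label{eq:res}
\|u\|_1\le C\e^{-1}\|a_\lambda(u,\cdot)\|_*,\qquad u\in V(\omega_\e).
\end{equation}
Otherwise Proposition \ref{prop:red}(a) would give an eigenvalue of $H$ on the boundary circle.

Suppose that, along a sequence, the disc contains no $\mu$ for which $\lambda$ is an eigenvalue. The inverse of $a_\lambda$ is then holomorphic in the disc, and by the maximum principle \eqref{eq:res} holds at $\mu=\mu_j$. At this point solve $a_\lambda(u,\cdot)=\e\langle\Phi_\e\phi,\cdot\rangle$ with $\Phi=\bar\psi_j$. The solutions are bounded in $H^1$, so Proposition \ref{prop:red}(b) gives $(H-\mu_j)\psi_\infty=\bar\psi_j$. Multiplying by $\psi_j$ and integrating by parts, we get $0=\int|\psi_j|^2$, which is false. Since $\delta$ is arbitrarily small, the proposition follows.
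\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ell}]
The first assertion of (i) is contained in Proposition \ref{prop:exist}. For the second, take $R_1\in(R_+,R_{\rm high})$ in Proposition \ref{prop:1d}. The resulting eigenvalue is simple by (P). The triple is then admissible by parts (a) and (c) of that proposition, and $R_+\le R<R_1$.

We turn to (ii). For $(d,\beta)\ne(1,0)$ we have $R_-d^3\tau<R_-$, so $\lambda_*\notin\Sigma_{d,\beta}$. Since $\Re\lambda^0(k,R_-)\le0$ with equality at $k=\alpha_*$, we have $\pa_k\Re\lambda^0=0$ there. By \eqref{eq:qb},
\[
\Re q=3R_-t_*>0,\qquad\Re b=R_-t_*/(2\alpha_*^2)>0 .
\]
So the critical triple is admissible. Put $\kappa=\Re\mu_0/t_*>0$.

Let $\kappa'>\kappa$, $\alpha=\alpha_*$ and $R=R_-+\kappa'\e$. Proposition \ref{prop:exist} gives an eigenvalue with real part $(\kappa'-\kappa)t_*\e+o(\e)>0$. Hence $R_c(\omega_\e)\le R_-+\kappa'\e$ for small $\e$.

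Now let $0<\kappa'<\kappa$. Suppose that, along a sequence, there are eigenvalues with $\Re\lambda>0$ and $R\le R_-+\kappa'\e$. By \eqref{eq:box} and Proposition \ref{prop:lower}, any limit point of $(\alpha,R,\lambda)$ satisfies $\lambda\in\Sigma_{d,\beta}$ with $R_-\le Rd^3\tau\le R\le R_-$. Thus $d=\tau=1$, and (P) shows that $(\alpha,R,\lambda)\to(\alpha_*,R_-,\lambda_*)$.

Near this point $\Re\lambda^0$ increases with $R$, and $\Re\lambda^0(\alpha,R_-)\le0$. Therefore
\[
\Re\mu\le\e^{-1}\Re\lambda^0(\alpha,R)\le\kappa't_*+o(1).
\]
Proposition \ref{prop:red}(a) then gives an eigenvalue of $H$ with real part at most $\kappa't_*<\Re\mu_0$. There is no such eigenvalue, and \eqref{eq:hocking} is proved.
\end{proof}

\end{document}
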